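\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\cw}{cw}

\title[Linear sweepouts in min-max theory]{On linear sweepouts and the Courant--Fischer formula in min-max theory}
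\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov's volume spectrum $\{\omega_p(M,g)\}_{p\geq1}$ of a closed manifold $(M^{n+1},g)$ is defined through nonlinear families of hypersurfaces. Its linear counterpart is
\[
\ell_p(M,g):=\inf_V\ \sup_{0\neq f\in V}\cH^n_g(\{f=0\}),
\]
where $V$ ranges over $(p+1)$-dimensional spaces of finite sums of Laplace--Beltrami eigenfunctions. Talipov conjectured that $\ell_p=\omega_p$, which would be the Courant--Fischer formula for the volume spectrum. We show that this formula holds up to a logarithm, and no better. Every metric satisfies
\[
\omega_p\leq\ell_p\leq C(n)\log(p+1)\,\omega_p .
\]
Conversely, for each $p$, every closed manifold of dimension at least three, and every orientable surface of large enough genus, carries a metric with $\ell_p\geq c(n)\log(p+1)\,\omega_p$. In particular, the conjecture is false in every dimension. It also fails at $p=2$ for real-analytic metrics arbitrarily close to the round one on $S^{n+1}$, $n\geq2$. The sharp lower bound rests on an $L^1$ entropy inequality for matrix-valued functions of a multiscale Gaussian field.
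\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M^{n+1},g)$ is a smooth closed connected Riemannian manifold and $n\geq1$. Fix an orthonormal basis $\phi_0,\phi_1,\ldots$ of real Laplace--Beltrami eigenfunctions, with eigenvalues $\lambda_0\leq\lambda_1\leq\ldots$, and write $E_N(g):=\operatorname{span}\{\phi_0,\ldots,\phi_N\}$. The Courant--Fischer formula recovers each eigenvalue from linear spaces of functions:
\[
\lambda_p=\inf_{\dim V=p+1}\ \sup_{0\neq f\in V}\frac{\int_M|\nabla f|^2}{\int_M f^2}.
\]

Gromov \cite{Gromov} defined a spectrum for the area functional by replacing linear spaces with topologically nontrivial families. Let $\mathcal C(M)$ be the space of Caccioppoli sets with the $L^1$-topology, and $\mathcal B(M;\mathbb Z_2)$ the space of their boundaries. The boundary map is a double cover. It is classified by a class $\bar\lambda\in H^1(\mathcal B(M;\mathbb Z_2);\mathbb Z_2)$, which generates the cohomology ring by Almgren's theorem \cite{Almgren}. A \emph{$p$-sweepout} is a continuous map $\Phi$ from a finite complex to $\mathcal B(M;\mathbb Z_2)$ with $\Phi^*(\bar\lambda^p)\neq0$, and the \emph{$p$-width} is
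\[
\omega_p(M,g):=\inf_\Phi\ \sup_x\ \mathbf M_g(\Phi(x)).
\]
For instance, a continuous family $\Omega_\theta\in\mathcal C(M)$, $\theta\in S^p$, with $\Omega_{-\theta}=M\setminus\Omega_\theta$ defines a $p$-sweepout. We write $\Per(\Omega):=\mathbf M_g(\partial\Omega)$.

The widths resemble eigenvalues in many ways. Gromov \cite{Gromov} and Guth \cite{Guth} found their order of growth, and Liokumovich--Marques--Neves \cite{LMN} proved that they obey a Weyl law. They are areas of minimal hypersurfaces. This was used by Marques--Neves \cite{MN}, Irie--Marques--Neves \cite{IMN} and Song \cite{Song} to solve Yau's conjecture on the existence of infinitely many such hypersurfaces.

It is less clear whether the nonlinear families in Gromov's definition are really needed. For $p=1$, Chambers--Liokumovich \cite{CL} showed that sweepouts can be made nested at an arbitrarily small cost. On the round two-sphere, Chodosh--Mantoulidis \cite{CM} showed that linear spaces of polynomials are optimal for every $p$. Marques--Neves \cite{MN,Neves} proposed that the nodal sets of $E_p(g)$ are asymptotically optimal on every manifold, and Beck--Becker-Kahn--Hanin \cite{BBKH} proved that these nodal sets form a $p$-sweepout. Talipov \cite{Talipov} disproved the proposal. He also proved a filtration formula: \emph{nonlinear} families of nodal sets in $\mathbb P(E_N(g))$ recover $\omega_p(M,g)$ as $N\to\infty$. He then considered
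\[
\ell_p^N(M,g):=\inf_{\substack{V\subset E_N(g)\\ \dim V=p+1}}\ \sup_{0\neq f\in V}\cH_g^n(\{f=0\}).
\]
We call $\ell_p(M,g):=\lim_{N\to\infty}\ell_p^N(M,g)$ the \emph{linear $p$-width}. By \cite{BBKH}, $\omega_p\leq\ell_p$.

\begin{conjecture}[Talipov's linear filtration conjecture, {\cite[Section 2]{Talipov}}]
\label{conj:linear}
The equality $\ell_p(M,g)=\omega_p(M,g)$ holds for all $p\geq1$.
\end{conjecture}

We determine how far this is from being true. The first result is that linear spaces lose at most a logarithm, with no assumption on curvature or topology.

\begin{theorem}
\label{thm:upper}
There is $C(n)$ such that, for every $(M^{n+1},g)$ and every $p\geq1$,
\[
\ell_p(M,g)\leq C(n)\sum_{\substack{j\geq0\\ 2^j\leq p}}\omega_{2^j}(M,g)\leq C(n)(1+\log_2p)\,\omega_p(M,g).
\]
\end{theorem}

The main result of the paper is that the logarithmic loss does occur.

\begin{theorem}
\label{thm:lower}
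For every $n\geq1$ there is $c(n)>0$ with the following property. Let $p\geq1$. If $n\geq2$, let $M$ be any closed connected $(n+1)$-manifold. If $n=1$, let $M$ be a closed orientable surface whose genus is sufficiently large in terms of $p$. Then $M$ carries a smooth metric $g$ such that
\[
\ell_q(M,g)\geq c(n)\log(q+1)\,\omega_p(M,g)\qquad\text{for all }1\leq q\leq p.
\]
\end{theorem}

Thus, on every closed connected manifold of dimension $n+1\geq3$,
\[
c(n)\log(p+1)\leq\sup_g\frac{\ell_p(M,g)}{\omega_p(M,g)}\leq C(n)\log(p+1)
\]
after adjusting $C(n)$. Since $p$ may be much larger than $q$ in Theorem \ref{thm:lower}, shifting the index does not repair Conjecture \ref{conj:linear} either.

The metrics in Theorem \ref{thm:lower} are close to graphs. The exact equality also fails for very regular metrics.

\begin{proposition}
\label{prop:round}
For every $n\geq2$ there is a polynomial $\varphi$ on $S^{n+1}$ such that the metrics $g_\varepsilon=(1+\varepsilon\varphi)^{2/n}g_{\mathrm{round}}$ satisfy
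\[
\omega_2(S^{n+1},g_\varepsilon)<\ell_2(S^{n+1},g_\varepsilon)
\]
for all sufficiently small $\varepsilon>0$.
\end{proposition}

\begin{remark}
Eigenfunctions play no special role. The lower bounds hold for every linear space of continuous functions. The upper bound holds with $E_N(g)$ replaced by any increasing sequence of subspaces whose union is dense in $C^\infty(M)$. The sweepouts used in Theorem \ref{thm:lower} are parametrized by $\mathbb{RP}^p$, so the loss is caused by linearity and not by the topology of the parameter space.
\end{remark}

\medskip
\noindent\textbf{Outline.} Section \ref{sec:discussion} contains some consequences and questions. Proposition \ref{prop:round} and Theorem \ref{thm:lower} are proved in Section \ref{sec:lower}, and Theorem \ref{thm:upper} in Section \ref{sec:upper}.

We first describe the idea behind Theorem \ref{thm:lower}. A model to keep in mind is a quotient map from $\ell^1$ onto $\ell^2$. It has a continuous right inverse by the Bartle--Graves theorem, but no bounded linear one.

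As in Colin de Verdi\`ere's work on the Laplace spectrum \cite{CdV}, we thicken a weighted graph into a metric on $M$. The vertices of the graph are sign vectors $(x_a)$, indexed by a fine net of points $a\in S^p$. Each coordinate cut $\{x_a=1\}$ has bounded weight. The vertices carry a probability measure under which $x_a$ is essentially the sign of a Gaussian field at $a$. Neighboring coordinate cuts then nearly coincide, and they can be joined into a $p$-sweepout of bounded mass.

A linear space $V$, on the other hand, maps $M$ to a projective space. We put this map in isotropic position, as Forster \cite{Forster} did to bound the sign-rank of matrices. The average of the corresponding rank-one projections then has entropy $\log\dim V$. The nodal measure of a random element of $V$ controls the total variation of the map. So it remains to bound entropy by total variation, with a constant independent of $p$.

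This is Proposition \ref{prop:entropy}, the main new tool. We take the field to be a sum of independent contributions from $L\gg p$ dyadic scales, each of variance $1/L$, and follow the semigroup method of Bakry--\'Emery \cite{BE}. In the Gaussian integration by parts we stop the noise along each sequence of scales as soon as it becomes large. The stopped noise is bounded at every point of $S^p$ simultaneously. What is discarded costs only a small fraction of the Fisher information at half the time, and is absorbed.

For Theorem \ref{thm:upper}, we replace $M$ by a fine net, order its points, and use polynomials of degree at most $p$ in this order. The order comes from $\log_2p$ rounds of bisection. Recursive bisection was used to bound widths by Balacheff--Sabourau \cite{BS} and Glynn-Adey--Liokumovich \cite{GL}, who balance volumes. We balance a penalized packing number instead. Each round is then paid for by the Lusternik--Schnirelmann inequality of Gromov and Guth, and no geometric bounds enter.

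\section{Discussion and open questions}
\label{sec:discussion}

For a fixed metric, the Weyl law \cite{LMN} shows that the sum in Theorem \ref{thm:upper} is comparable to its last term when $p$ is large. Hence every smooth metric satisfies
\[
\limsup_{p\to\infty}\frac{\ell_p(M,g)}{\omega_p(M,g)}\leq C'(n).
\]
The corresponding boundedness for the particular space $E_p(g)$ was asked by Neves \cite{Neves}. As observed in \cite{Talipov}, it would imply Yau's upper bound for nodal sets, to which smooth counterexamples have recently been announced \cite{OpenAI}.

The metric in Theorem \ref{thm:lower} depends on $p$, so we do not decide the following.

\begin{question}
Does $\ell_p(M,g)/\omega_p(M,g)\to1$ as $p\to\infty$ for every fixed $(M,g)$?
\end{question}

The proof of Theorem \ref{thm:upper} uses only one property of a $j$-sweepout: its domain cannot be covered by $j$ open sets over which the double cover is trivial. This is the condition defining the Krasnoselskii genus. Therefore the spectra defined by genus, by cohomology, by families over $\mathbb{RP}^p$, and by linear spaces all agree up to a factor $C(n)\log(p+1)$.

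Two quantitative points remain open.

\begin{question}
Can the constant in Theorem \ref{thm:upper} be chosen independently of $n$?
\end{question}

\begin{question}
Is $\ell_p(S^2,g)/\omega_p(S^2,g)$ bounded independently of $p$ and $g$?
\end{question}

\section{Counterexamples to the linear filtration conjecture}
\label{sec:lower}

If $f$ is continuous and $\cH^n(\{f=0\})<\infty$, then $\{f=0\}$ has zero volume, and Federer's criterion \cite[4.5.11]{Federer} gives
\begin{equation}
\label{eq:federer}
\Per(\{f>0\})\leq\cH^n(\{f=0\}).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:round}]
Write the points of $S^{n+1}$ as $(z_1,z_2,x')\in\mathbb C^2\times\R^{n-2}$. The even polynomial
\[
\psi:=(|z_1|^2-\tfrac12)^2+|z_2-2z_1^3|^2+|x'|^2\geq0
\]
vanishes exactly on the curve $\gamma(t)=2^{-1/2}(e^{it},e^{3it},0)$, and $\gamma(t+\pi)=-\gamma(t)$. The Funk transform multiplies each even spherical harmonic by a nonzero constant. So there is a polynomial $\varphi$ whose integral over the equator $a^\perp\cap S^{n+1}$ equals $\psi(a)$. Let $\sigma_n$ be the area of an equator.

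The caps $\{\langle x,\gamma(t)\rangle>s\}$, with $(s,\sqrt{1-s^2}\,e^{it})\in S^2$, define a $2$-sweepout. Their $g_\varepsilon$-perimeters are at most $\sigma_n(1-s^2)+C\varepsilon|s|$. Hence $\omega_2(g_\varepsilon)\leq\sigma_n+C\varepsilon^2$.

Suppose that $\ell_2(g_\varepsilon)=\omega_2(g_\varepsilon)$ along a sequence $\varepsilon\to0$. Choose three-dimensional spaces $V_\varepsilon$ whose nodal sets have $g_\varepsilon$-measure at most $\sigma_n+C\varepsilon^2$. Fix $t$ and let $b=(ie^{it},0,0)$. By the Borsuk--Ulam theorem there is $0\neq f_\varepsilon\in V_\varepsilon$ with
\[
\int\sgn f_\varepsilon=\int\langle b,x\rangle\sgn f_\varepsilon=0,
\]
where we integrate with respect to the round volume. The set $\Omega_\varepsilon=\{f_\varepsilon>0\}$ has round perimeter $P_\varepsilon\geq\sigma_n$ by the isoperimetric inequality, while \eqref{eq:federer} gives
\[
P_\varepsilon+\varepsilon\int_{\partial^*\Omega_\varepsilon}\varphi\leq\sigma_n+C\varepsilon^2 .
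\]
Thus $P_\varepsilon\to\sigma_n$ and $\int_{\partial^*\Omega_\varepsilon}\varphi\leq C\varepsilon$. Along a subsequence, $\Omega_\varepsilon$ converges in $L^1$ to a hemisphere with some pole $a$, and the perimeter measures converge weakly. So $\psi(a)\leq0$ and $\langle a,b\rangle=0$, which forces $a=\pm\gamma(t)$. Changing the sign of $f_\varepsilon$, we may assume $a=\gamma(t)$.

Do this for four values $t_i$ such that the $\gamma(t_i)$ are linearly independent. The resulting functions satisfy a nontrivial relation $\sum c_if_{\varepsilon,i}=0$. Choose signs $e_i=\pm1$ with $e_ic_i\geq0$, and pass to a subsequence on which they are constant. Then $\bigcap_i\{e_if_{\varepsilon,i}>0\}$ is empty. Its limit $\bigcap_i\{e_i\langle x,\gamma(t_i)\rangle>0\}$ has positive volume, a contradiction.
\end{proof}

We turn to Theorem \ref{thm:lower}. Fix $p\geq1$, put $k:=p+1$, and let $L$ be an integer which is large in terms of $k$.

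For $1\leq l\leq L$, the \emph{walls of level $l$} are the hyperplanes $\{a_i=j2^{L-l}\}\subset\R^k$ with $j$ odd. They cut $\R^k$ into open cubes, the \emph{cells of level $l$}. A hyperplane is a wall of at most one level. A wall of level less than $l$ which meets a cell of level $l$ is one of the $k$ coordinate hyperplanes through its center. Set
\[
\Sigma:=\{a\in\R^k:\|a\|_\infty=2^L+\tfrac12\},\qquad I:=\Sigma\cap(\mathbb Z+\tfrac12)^k .
\]
We identify $\Sigma$ radially with $S^p$, and regard it as a complex of unit cubes with vertex set $I$. For $a\in I$, let $u_l(a)$ be the cell of level $l$ containing $a$. Let $\cU$ be the finite set of all these cells. The description of the walls gives the following.

\begin{itemize}
\item[(C1)] $u_l(a)\neq u_l(-a)$ for all $l$.
\item[(C2)] If $a,b$ are vertices of a common cube of $\Sigma$, then $u_l(a)=u_l(b)$ for all but at most $k$ levels.
\item[(C3)] If $u\in\cU$ has level $l$, the points $a\in I\cap u$ give at most $2^k$ different sequences $(u_1(a),\ldots,u_l(a))$. Any two of them differ in at most $k$ places.
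\end{itemize}

Let $\cP(u)$ be the set of cells occurring in the sequences of (C3), and let $\cP(a):=\bigcup_l\cP(u_l(a))$. Then $\#\cP(a)\leq2^kL^2$. For $z\in\R^{\cU}$ define
\[
Z_l(a,z):=\frac1{\sqrt L}\sum_{j\leq l}z_{u_j(a)},\qquad
\Gamma_a(z):=1+\max_l|Z_l(a,z)|+\frac k{\sqrt L}\max_{u\in\cP(a)}|z_u| .
\]
Let $A_a\in\R^{\cU}$ be the unit vector with $\langle A_a,z\rangle=Z_L(a,z)$. We equip $\R^{\cU}$ with the standard Gaussian measure. The function $\Gamma_a-1$ is a seminorm. Doob's inequality and the usual bound for the maximum of Gaussian variables give, for large $L$,
\begin{equation}
\label{eq:gamma}
\E\,\Gamma_a\leq4 .
\end{equation}

Let $\cD_m$ be the set of real positive semidefinite $m\times m$ matrices of trace one. Write $H(\rho):=-\tr\rho\log\rho$ for the entropy and $\|\cdot\|_1$ for the trace norm.

\begin{proposition}
\label{prop:entropy}
There is an absolute constant $C_0$ such that the following holds when $L$ is large in terms of $k$. Let $R:\R^{\cU}\to\cD_m$ be Lipschitz, and suppose that
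\[
\nabla R=\sum_{a\in I}A_a\otimes G_a\quad\text{a.e.},
\]
where the $G_a$ are bounded measurable functions with values in symmetric matrices. Then
\[
H(\E R)-\E H(R)\leq C_0\,\mathcal E,\qquad\text{where}\quad\mathcal E:=\sum_{a\in I}\E\bigl[\Gamma_a\|G_a\|_1\bigr].
\]
\end{proposition}

\begin{proof}
Mixing $R$ with a small multiple of the identity, we may assume that $R$ is uniformly positive definite. For a positive definite $\rho$ and symmetric $X,Y$, put
\[
J_\rho Y:=\int_0^\infty(\rho+s)^{-1}Y(\rho+s)^{-1}\,ds,\qquad\langle X,Y\rangle_\rho:=\tr(XJ_\rho Y).
\]
The map $J_\rho$ is the derivative of the logarithm at $\rho$. It preserves the matrix order, and $J_\rho\rho=\mathrm{Id}$. The form $\langle\cdot,\cdot\rangle_\rho$ is an inner product. By Lieb's theorem \cite{Lieb}, the function $(\rho,Y)\mapsto\|Y\|_\rho^2$ is jointly convex.

\medskip
\noindent\textbf{Step 1: the semigroup.}
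Let $P_t$ be the Ornstein--Uhlenbeck semigroup, and set
\[
\rho_t:=P_tR,\qquad\cI(t):=\sum_{u\in\cU}\E\|\partial_u\rho_t\|_{\rho_t}^2 .
\]
The function $\cI$ is bounded, and integration by parts gives $\frac d{dt}\E H(\rho_t)=\cI(t)$. Since $\nabla P_s=e^{-s}P_s\nabla$, joint convexity bounds the decay of $\cI$. Thus
\begin{equation}
\label{eq:debruijn}
H(\E R)-\E H(R)=\int_0^\infty\cI(t)\,dt,\qquad\cI(t+s)\leq e^{-2s}\cI(t).
\end{equation}
We will prove that
\begin{equation}
\label{eq:recursion}
\cI(2t)\leq\frac{52\,\mathcal E}{\sqrt t}+\frac14\cI(t)\qquad\text{for }0<t\leq\tfrac12 .
\end{equation}
Given this, the finite number $\Theta:=\sup_{0<t\leq1}\sqrt t\,\cI(t)$ satisfies $\Theta\leq52\sqrt2\,\mathcal E+\frac{\sqrt2}4\Theta$. By \eqref{eq:debruijn}, $\int_0^\infty\cI\leq\frac52\Theta$, and the proposition follows.

\medskip
\noindent\textbf{Step 2: stopping the noise.}
Fix $0<t\leq\frac12$ and let $\alpha:=e^{-t}$, $\beta:=\sqrt{1-\alpha^2}$. Then $\alpha>\frac12$ and $\beta\geq\sqrt t$. Let $z,\xi$ be independent standard Gaussian vectors in $\R^{\cU}$, and put
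\[
y:=\alpha z+\beta\xi,\qquad\eta:=\beta z-\alpha\xi .
\]
Then $y$ and $\eta$ are also independent standard Gaussian vectors, and
\begin{equation}
\label{eq:mehler}
\rho_{2t}(z)=\E[\rho_t(y)\mid z],\qquad\partial_u\rho_{2t}(z)=\alpha\,\E[\partial_u\rho_t(y)\mid z].
\end{equation}
Let $\chi:\R\to[0,1]$ be the piecewise linear even function which equals $1$ on $[0,L^{1/4}]$ and $0$ on $[L^{1/4}+1,\infty)$, and is linear in between.

We define random vectors $\gamma,h\in\R^{\cU}$ by induction on the level. Call a cell $u$ of level $l$ \emph{open} if
\begin{equation}
\label{eq:open}
|Z_{l-1}(b,h)|\leq2|Z_{l-1}(b,z)|+12\qquad\text{for some }b\in I\cap u .
\end{equation}
In particular, all cells of level one are open. If $u$ is open, set
\[
\gamma_u:=\chi(\eta_u),\qquad h_u:=\xi_u\chi(\eta_u)+\alpha\chi'(\eta_u).
\]
Otherwise set $\gamma_u=h_u=0$. Whether $u$ is open depends only on $z$ and on the coordinates of $\xi$ at lower levels. Gaussian integration by parts in $\xi_u$ therefore gives
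\begin{equation}
\label{eq:ibp}
\beta\,\E[\gamma_u\,\partial_u\rho_t(y)\mid z]=\E[h_u\,\rho_t(y)\mid z].
\end{equation}

\noindent\textbf{Claim 1.} Almost surely, $|\langle A_a,h\rangle|\leq13\,\Gamma_a(z)$ for every $a\in I$.

\smallskip
Since $\xi=(\beta z-\eta)/\alpha$, we have $|h_u|\leq2(|z_u|+L^{1/4}+2)$ for all $u$. Let $l$ be the last level at which $u:=u_l(a)$ is open, and let $b$ be as in \eqref{eq:open}. Put $\zeta:=L^{-1/2}\max_{u'\in\cP(u)}|z_{u'}|$. By (C3), for large $L$,
\begin{align*}
|\langle A_a,h\rangle|=|Z_l(a,h)|
&\leq|Z_{l-1}(b,h)|+\frac{2k+1}{\sqrt L}\max_{u'\in\cP(u)}|h_{u'}|\\
&\leq\bigl(2|Z_{l-1}(a,z)|+4k\zeta+12\bigr)+(6k\zeta+1).
\end{align*}
This proves the claim.

\smallskip
\noindent\textbf{Claim 2.} For every $u\in\cU$ there is an event of probability at least $\frac{15}{16}$, depending only on $\eta$, on which $\gamma_u=1$.

\smallskip
Choose $a\in I\cap u$, and consider the event that
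\[
|Z_l(a,\eta)|\leq6\quad\text{and}\quad|\eta_{u_l(a)}|<L^{1/4}\qquad\text{for all }l .
\]
By Kolmogorov's maximal inequality, it fails with probability at most $\frac1{36}+2Le^{-\sqrt L/2}\leq\frac1{16}$. On this event we show by induction that each $u_l(a)$ is open. If the earlier cells of $a$ are open, then $h=\xi$ on them, so
\[
Z_{l-1}(a,h)=\alpha^{-1}\bigl(\beta Z_{l-1}(a,z)-Z_{l-1}(a,\eta)\bigr).
\]
Hence \eqref{eq:open} holds with $b=a$. This proves the claim.

\medskip
\noindent\textbf{Step 3: proof of \eqref{eq:recursion}.}
Write $\rho:=\rho_{2t}(z)$. By \eqref{eq:mehler} and \eqref{eq:ibp}, $\partial_u\rho=X_u+Y_u$, where
\[
X_u:=\frac\alpha\beta\,\E[h_u\,\rho_t(y)\mid z],\qquad
Y_u:=\alpha\,\E[(1-\gamma_u)\,\partial_u\rho_t(y)\mid z].
\]

Let $X(a):=\sum_u(A_a)_uX_u$. Since $\rho_t(y)$ is positive definite, Claim 1 gives $\pm X(a)\leq13\beta^{-1}\Gamma_a(z)\,\rho$. So $J_\rho X(a)$ has operator norm at most $13\beta^{-1}\Gamma_a(z)$. Since $\nabla\rho_{2t}=\alpha^2\sum_aA_a\otimes P_{2t}G_a$, we obtain
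\[
\E\sum_u\langle\partial_u\rho,X_u\rangle_\rho
=\alpha^2\,\E\sum_a\tr\bigl(P_{2t}G_a\,J_\rho X(a)\bigr)
\leq\frac{13}\beta\sum_a\E\bigl[\|G_a\|_1\,P_{2t}\Gamma_a\bigr]
\leq\frac{52\,\mathcal E}{\sqrt t}.
\]
Here we used the symmetry of $P_{2t}$ and the bound $P_{2t}\Gamma_a\leq\Gamma_a+3\leq4\Gamma_a$, which follows from \eqref{eq:gamma}.

Next, joint convexity, Claim 2, and the independence of $y$ and $\eta$ give
\[
\E\sum_u\|Y_u\|_\rho^2\leq\sum_u\E\bigl[(1-\gamma_u)^2\|\partial_u\rho_t(y)\|^2_{\rho_t(y)}\bigr]\leq\frac1{16}\cI(t).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:debruijn},
\[
\E\sum_u\langle\partial_u\rho,Y_u\rangle_\rho\leq\tfrac14\sqrt{\cI(2t)\cI(t)}\leq\tfrac14\cI(t).
\]
Adding the two estimates proves \eqref{eq:recursion}.
\end{proof}

We now transfer this inequality to a graph. By compactness there is $K_p\geq1$ such that
\begin{equation}
\label{eq:purity}
H(\rho)\leq\tfrac1{10}+K_p(1-\tr\rho^2)\qquad\text{for all }\rho\in\cD_m,\ m\leq p+1 .
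\end{equation}

\begin{lemma}
\label{lem:cube}
Let $0<\delta\leq1/K_p$, and let $L$ be large in terms of $k$ and $\delta$. There exist a finite graph with vertex set $Q$ and edge weights $w\geq0$, a probability measure $\mu$ on $Q$, and functions $\sigma_a:Q\to\{\pm1\}$, $a\in I$, with $\sigma_{-a}=-\sigma_a$, such that the following hold.
\begin{itemize}
\item[(i)] The edges on which $\sigma_a$ changes sign have total weight at most $10$.
\item[(ii)] If $a,b$ are vertices of a common cube of $\Sigma$, then $\mu(\{\sigma_a\neq\sigma_b\})\leq3\delta$.
\item[(iii)] For $m\leq p+1$ and $\Pi:Q\to\cD_m$, let $D(\Pi):=\sum_{e=xx'}w_e\|\Pi(x)-\Pi(x')\|_1$. Then
\[
H\Bigl(\int\Pi\,d\mu\Bigr)\leq(C_0+1)D(\Pi)+\frac1{10}+K_p\int(1-\tr\Pi^2)\,d\mu .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $I_+\subset I$ contain one point of each antipodal pair. Let $Q:=\{\pm1\}^{I_+}$ with the edges of the hypercube, and let $\sigma_{\pm a}(x):=\pm x_a$. For a standard Gaussian vector $\xi\in\R^{\cU}$ put
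\[
Y_a:=\langle A_a-A_{-a},\xi\rangle,\qquad m_a:=\max\{-1,\min\{1,Y_a/\delta\}\}.
\]
By (C1), $Y_a$ has variance $2$, so $\mathbb P(|Y_a|<s)\leq s$. Let $\mu_\xi$ be the product probability measure on $Q$ with means $m_a$, and let $\mu:=\E\mu_\xi$. For an edge $e=\{x,x'\}$ in the direction $a$, write $\mu_\xi(e):=\mu_\xi(x)+\mu_\xi(x')$ and define
\[
w_e:=\delta^{-1}\,\E\bigl[\mathbf 1_{\{|Y_a|<\delta\}}\,(\Gamma_a+\Gamma_{-a})\,\mu_\xi(e)\bigr].
\]

Write $\xi=\xi^\perp+\frac12Y_a(A_a-A_{-a})$, with $\xi^\perp$ independent of $Y_a$. By \eqref{eq:gamma} and Jensen's inequality, $\E[\Gamma_{\pm a}\mid Y_a]\leq4+|Y_a|$. The numbers $\mu_\xi(e)$ sum to one over the edges in the direction $a$. This gives (i).

For $a,b$ as in (ii), property (C2) gives $\E|Y_a-Y_b|\leq2\sqrt{2k/L}$. Hence, for large $L$,
\[
\mu(\{\sigma_a\neq\sigma_b\})\leq\mathbb P(|Y_a|<2\delta)+\mathbb P(|Y_a-Y_b|>\delta)\leq3\delta .
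\]

For (iii), let $R(\xi):=\int\Pi\,d\mu_\xi$. This is a multilinear function of the $m_a$, $a\in I_+$. By the chain rule, $\nabla R=\sum_{a\in I}A_a\otimes G_a$ with
\[
G_{\pm a}=\pm\,\delta^{-1}\mathbf 1_{\{|Y_a|<\delta\}}\frac{\partial R}{\partial m_a},\qquad
\Bigl\|\frac{\partial R}{\partial m_a}\Bigr\|_1\leq\frac12\sum_{e=xx'}\mu_\xi(e)\|\Pi(x)-\Pi(x')\|_1,
\]
the sum being over the edges in the direction $a$. So Proposition \ref{prop:entropy} gives
\[
H\Bigl(\int\Pi\,d\mu\Bigr)\leq C_0D(\Pi)+\E H(R).
\]
Given $\xi$, let $x,x'$ be independent with law $\mu_\xi$. They can differ in the coordinate $a$ only if $|Y_a|<\delta$. Changing one coordinate at a time, we get $\E\|\Pi(x)-\Pi(x')\|_1\leq\delta D(\Pi)$. Therefore
\[
\E(1-\tr R^2)=\E\bigl(1-\tr\Pi(x)\Pi(x')\bigr)\leq\int(1-\tr\Pi^2)\,d\mu+\delta D(\Pi),
\]
and (iii) follows from \eqref{eq:purity}.
\end{proof}

The next lemma turns a graph into a metric. For a weighted graph we write $\deg v:=\sum_{e\ni v}w_e$.

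\begin{lemma}
\label{lem:thicken}
Let $\mathcal G$ be a finite graph without isolated vertices, with edge weights $w\geq0$, and let $p\geq1$. Let $M$ be any closed connected $(n+1)$-manifold if $n\geq2$, or a closed orientable surface of sufficiently large genus if $n=1$. Then there are a metric $g$ on $M$ and absolutely continuous probability measures $\nu_v$ on $M$, indexed by the vertices, with the following properties.
\begin{itemize}
\item[(a)] For every $\Omega\in\mathcal C(M)$, the numbers $\varphi_v:=\nu_v(\Omega)$ satisfy
\[
\sum_{e=vv'}w_e|\varphi_v-\varphi_{v'}|+\sum_v\deg v\cdot\varphi_v(1-\varphi_v)\leq C(n)\Per(\Omega).
\]
\item[(b)] Given any odd continuous functions $s_v:S^p\to[-1,1]$, we have
\[
\omega_p(M,g)\leq1+C(n)\sup_{\theta\in S^p}\Biggl(\ \sum_{\substack{e=vv'\\ s_v(\theta)s_{v'}(\theta)=-1}}w_e+(p+1)\sum_{|s_v(\theta)|<1}\deg v\Biggr).
\]
\end{itemize}
\end{lemma}

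\begin{proof}
Increase the weights slightly to positive rational numbers and rescale. It then suffices to treat positive integer weights and to prove (b) with $1$ replaced by an arbitrarily small number. Replace each edge $e$ by $w_e$ parallel edges of weight one.

Let $r_v:=3\lceil(\deg v)^{1/n}\rceil$ and $B_v:=[0,r_v]^{n+1}$. Divide the top face of $B_v$ into $n$-cubes of side $3$. At the centers of $\deg v$ of them, stand a unit $(n+1)$-cube, one for each edge at $v$. Call the union $N_v$. For $0\leq\varepsilon\leq\frac13$, let $N_v^\varepsilon$ be the part of the closed $\varepsilon$-neighborhood of $N_v$, in the maximum norm, that lies at height at most $r_v+1$. For each edge, glue the two corresponding top faces by an isometry compatible with the orientations.

The result $N^\varepsilon$ is a flat oriented handlebody, made of $0$-handles and $1$-handles. So the interior of $N^{1/3}$ embeds in $M$. Choose a metric $g_0$ on $M$ which agrees with the flat metric on $N^{1/4}$, and let $M_\infty$ be the closure of $M\setminus N^{1/4}$. Let $g:=\varrho^2g_0$, where $0<\varrho\leq1$ is smooth, equal to $1$ on $N^0$, and equal to a small constant on $M_\infty$. Let $\nu_v$ be the normalized volume on $B_v$.

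For a smooth function $f$ put $f_v:=\int f\,d\nu_v$. The Poincar\'e and trace inequalities in a cube give
\[
\int_{\partial B_v}|f-f_v|+r_v^n\int|f-f_v|\,d\nu_v\leq C(n)\int_{B_v}|\nabla f| .
\]
The two unit cubes of an edge $vv'$ form a tube. The difference $|f_v-f_{v'}|$ is at most the integral of $|\nabla f|$ over this tube, plus the integrals of $|f-f_v|$ and $|f-f_{v'}|$ over its respective ends. Summing, and approximating $\chi_\Omega$ by smooth functions with convergence of the total variation, we get (a).

For (b), let $h$ be the height function on each $N_v^{1/4}$, and the restriction of a fixed Morse function on $M_\infty$. With $s_\infty:=0$, define on each of these pieces
\[
f_\theta:=s_v(\theta)+(1-|s_v(\theta)|)\sum_{j=0}^p\theta_jh^{j+1}.
\]
This is a nonzero polynomial in $h$ which is odd and continuous in $\theta$. So the sets $\{f_\theta>0\}$ define a $p$-sweepout. The boundary of $\{f_\theta>0\}$ is contained in the union of:
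\begin{itemize}
\item $\partial M_\infty$ and at most $p+1$ level sets of $h$ in $M_\infty$;
\item at most $p+1$ level sets of $h$ in each $N_v^{1/4}$ with $|s_v(\theta)|<1$;
\item the glued faces of those edges $vv'$ for which $s_v(\theta)s_{v'}(\theta)\neq1$.
\end{itemize}
The first contribution is as small as we wish if $\varrho$ is small on $M_\infty$. A level set in $N_v^{1/4}$ has area at most $C(n)\deg v$, and a glued face has area at most $C(n)$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We use parameters $W,\delta,L,T$, chosen in this order, which depend only on $n$ and $p$. Take $Q,w,\mu,\sigma_a$ from Lemma \ref{lem:cube}, and let $|w|$ be the total weight of the edges. Let $\mathcal G$ be the graph on $Q\times\{1,\ldots,T\}$ with two kinds of edges:
\begin{itemize}
\item \emph{horizontal} edges from $(x,t)$ to $(x',t)$, of weight $w_{xx'}/T$;
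\item \emph{vertical} edges from $(x,t)$ to $(x,t+1)$, of weight $W\mu(x)$.
\end{itemize}
Let $g$ and $\nu_v$ be given by Lemma \ref{lem:thicken}.

\medskip
\noindent\textbf{Step 1: $\omega_p(M,g)\leq C(n)$.}
For $\theta\in\Sigma$ and $a\in I$, let $\lambda_a(\theta):=\prod_i(1-|\theta_i-a_i|)_+$. These numbers sum to one. The $a$ with $\lambda_a(\theta)>0$ are vertices of one cube of $\Sigma$, so there are at most $2^p$ of them and no two are antipodal. Order $I$ so that $a$ and $-a$ are always consecutive. Divide $[0,T]$, in this order, into intervals $J_a(\theta)$ of length $T\lambda_a(\theta)$. Define
\[
s_{(x,t)}(\theta):=\sum_{a\in I}\bigl|J_a(\theta)\cap[t-1,t]\bigr|\,\sigma_a(x).
\]
These functions are continuous and odd, with values in $[-1,1]$.

Fix $\theta$. Let $Q_\theta$ be the set where the $\sigma_a$ with $\lambda_a(\theta)>0$ do not all agree. By Lemma \ref{lem:cube}(ii), $\mu(Q_\theta)\leq3\cdot2^p\delta$. For $x\notin Q_\theta$, the value $s_{(x,t)}(\theta)$ is $\pm1$ and does not depend on $t$. For all but at most $2^p$ values of $t$, the function $s_{(\cdot,t)}(\theta)$ is one of the $\sigma_a$. For all but at most $2^{p+1}$ values of $t$, it coincides with $s_{(\cdot,t+1)}(\theta)$. Using Lemma \ref{lem:cube}(i), the expression inside the supremum in Lemma \ref{lem:thicken}(b) is at most
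\[
10+C(p)\Bigl(W\delta+\frac{|w|}T\Bigr).
\]
Given $W$, choose $\delta$ small, then $L$ as in Lemma \ref{lem:cube}, and then $T\geq2$ large, so that this is at most $11$.

\medskip
\noindent\textbf{Step 2: from a linear space to matrices.}
Let $1\leq q\leq p$, and let $V$ be a $(q+1)$-dimensional space of continuous functions on $M$. Put
\[
\mathcal A:=\sup_{0\neq f\in V}\cH_g^n(\{f=0\}).
\]
We must show that $\mathcal A\geq c(n)\log(q+1)$. So we may assume that $\mathcal A\leq\log(p+1)$.

A basis of $V$ gives a map $F:M\to\R^{q+1}$, and the preimage of every hyperplane has zero volume. Let $\hat F:=F/|F|$ and $\nu:=\sum_x\mu(x)\nu_{(x,1)}$. We use the following theorem of Tyler \cite{Tyler}; see also \cite{Forster}. If a probability measure on $\R^{q+1}$ vanishes on all linear hyperplanes, then after a linear change of coordinates its radial projection to the sphere has second moment $\mathrm{Id}/(q+1)$. Thus we may choose the basis so that
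\begin{equation}
\label{eq:isotropic}
\int\hat F\otimes\hat F\,d\nu=\frac{\mathrm{Id}}{q+1}.
\end{equation}
Define $\Pi(v):=\int\hat F\otimes\hat F\,d\nu_v\in\cD_{q+1}$.

For vertices $v,v'$, possibly equal, let $\vartheta(v,v')$ be the mean angle between $\hat F(X)$ and $\hat F(X')$, where $X,X'$ are independent with laws $\nu_v,\nu_{v'}$. The projections onto two unit vectors at angle $\vartheta$ are at distance $2\sin\vartheta$ in the trace norm. Hence
\[
\|\Pi(v)-\Pi(v')\|_1\leq2\vartheta(v,v'),\qquad1-\tr\Pi(v)^2\leq\vartheta(v,v).
\]
Let $\theta\in S^q$ be uniformly distributed and $\varphi_v:=\nu_v(\{\theta\cdot F>0\})$. A random hyperplane separates two vectors at angle $\vartheta$ with probability $\vartheta/\pi$. So
\[
\frac{\vartheta(v,v')}\pi=\E\bigl[\varphi_v+\varphi_{v'}-2\varphi_v\varphi_{v'}\bigr]\leq\E\bigl[|\varphi_v-\varphi_{v'}|+2\varphi_v(1-\varphi_v)\bigr].
\]
By Lemma \ref{lem:thicken}(a) and \eqref{eq:federer},
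\begin{equation}
\label{eq:variation}
\sum_{e=vv'}w_e\|\Pi(v)-\Pi(v')\|_1+\sum_v\deg v\cdot\bigl(1-\tr\Pi(v)^2\bigr)\leq C(n)\mathcal A,
\end{equation}
where the sums run over the edges and vertices of $\mathcal G$.

\medskip
\noindent\textbf{Step 3: the entropy estimate.}
Write $\Pi_t:=\Pi(\cdot,t)$. We use the vertical edges in \eqref{eq:variation}, the normalization \eqref{eq:isotropic}, and the bound $\deg(x,t)\geq W\mu(x)$. They give, for every $t$,
\[
\Bigl\|\int\Pi_t\,d\mu-\frac{\mathrm{Id}}{q+1}\Bigr\|_1+\int(1-\tr\Pi_t^2)\,d\mu\leq\frac{C(n)\log(p+1)}W .
\]
Choose $W=W(n,p)$ so large that, for all $q\leq p$, this implies
\[
H\Bigl(\int\Pi_t\,d\mu\Bigr)\geq\log(q+1)-\frac1{10},\qquad K_p\int(1-\tr\Pi_t^2)\,d\mu\leq\frac1{10}.
\]
Lemma \ref{lem:cube}(iii) then gives
\[
(C_0+1)D(\Pi_t)\geq\log(q+1)-\frac3{10}\geq\frac12\log(q+1)\qquad\text{for every }t .
\]
The horizontal edges in \eqref{eq:variation} give $\frac1T\sum_tD(\Pi_t)\leq C(n)\mathcal A$. Therefore $\mathcal A\geq c(n)\log(q+1)$. Together with Step 1, this proves the theorem.
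\end{proof}

\section{The linear filtration inequality}
\label{sec:upper}

We need a bound for nodal sets which survives smooth perturbation. The following lemma is essentially contained in \cite{Bar,BBKH} and \cite[Section 4]{Talipov}. Here $B_1\subset B_2$ are balls in $\R^{n+1}$ centered at the origin.

\begin{lemma}
\label{lem:nodal}
Let $\mathcal F\subset C^\infty(\overline{B_2})$ be a compact set of real-analytic functions, none identically zero. Then $\cH^n(\{f=0\}\cap B_1)$ is bounded on a neighborhood of $\mathcal F$.
\end{lemma}

\begin{proof}
Let $f_0\in\mathcal F$ and $z\in\overline{B_1}$. Some homogeneous Taylor term of $f_0$ at $z$, say of degree $j$, is nonzero. So there is an orthonormal basis with $\partial_{e_i}^jf_0(z)\neq0$ for all $i$. This remains true on a ball around $z$ for all $f$ near $f_0$. In that ball, $\{f=0\}$ is countably $n$-rectifiable by \cite[Lemma 3]{Bar}. By Rolle's theorem it meets each line parallel to some $e_i$ at most $j$ times. The area formula for the $n+1$ coordinate projections bounds its measure. The lemma follows by compactness.
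\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Fix $p$, and let $\delta>0$ be small in terms of $g$ and $p$. Let $\mathcal X\subset M$ be a maximal $\delta$-separated set, so that $\#\mathcal X>p$. Join two points of $\mathcal X$ by an edge if their distance is at most $3\delta$. The resulting graph is connected, and its degrees are bounded by some $d=d(n)\geq1$.

For $S\subset U\subset\mathcal X$, let $\cut_U(S)$ be the number of edges between $S$ and $U\setminus S$. The \emph{cutwidth} $\cw(U)$ is the minimum, over all orderings of $U$, of the largest value of $\cut_U$ on an initial segment. Put
\[
\Lambda_j:=\max\Bigl\{\sum_{i=1}^j\cw(U_i):U_1,\ldots,U_j\subset\mathcal X\text{ pairwise disjoint}\Bigr\}.
\]
The sequence $\Lambda_j$ is nondecreasing. Discarding the smallest term shows that $\Lambda_j/j$ is nonincreasing.

\medskip
\noindent\textbf{Step 1: the packing inequality.}
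We show that
\begin{equation}
\label{eq:packing}
\delta^n\Lambda_j\leq C(n)\,\omega_j(M,g)\qquad\text{for all }j\geq1 .
\end{equation}
For $U\subset\mathcal X$ and $\varphi\in[-1,1]^{\mathcal X}$ define
\[
\mathcal Q_U(\varphi):=\sum_{\substack{\text{edges }vv'\\ v,v'\in U}}|\varphi_v-\varphi_{v'}|+\sum_{v\in U}(1-|\varphi_v|).
\]

\noindent\textbf{Claim.} If $\mathcal Q_U\leq\kappa$ along a path from some $\varphi$ to $-\varphi$, then $\cw(U)\leq4d\kappa$.

\smallskip
Call $S\subset U$ \emph{admissible} for $\varphi$ if it contains every $v\in U$ with $\varphi_v>\frac12$ and no $v$ with $\varphi_v<-\frac12$. Such a set satisfies $\cut_U(S)\leq2d\,\mathcal Q_U(\varphi)$. Any two admissible sets are connected through admissible sets by changing one vertex at a time, and nearby functions have a common admissible set. The path therefore gives a sequence of sets, from some $S$ to $U\setminus S$, which changes one vertex at a time and has all cuts at most $2d\kappa$. Taking symmetric differences with $S$, we get a sequence
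\[
\emptyset=S_0,S_1,\ldots,S_m=U,\qquad\#(S_{i+1}\setminus S_i)\leq1,\qquad\cut_U(S_i)\leq4d\kappa .
\]

We make it increasing by the argument of Bienstock--Seymour \cite{BienstockSeymour}. Among all such sequences of this length, choose one minimizing $\sum\cut_U(S_i)$, and then $\sum\#S_i$. We must have $\cut_U(S_i\cup S_{i+1})\geq\cut_U(S_{i+1})$, since otherwise we could replace $S_{i+1}$ by the union. By submodularity, $\cut_U(S_i\cap S_{i+1})\leq\cut_U(S_i)$. So $S_i$ may be replaced by the intersection, and minimality gives $S_i\subset S_{i+1}$. This proves the claim.

\smallskip
For $\Omega\in\mathcal C(M)$, let $\varphi_v(\Omega)$ be the mean of $2\chi_\Omega-1$ over $B_{\delta/2}(v)$. The Poincar\'e inequality in the balls $B_{4\delta}(v)$, which have bounded overlap, gives
\begin{equation}
\label{eq:poincare}
\delta^n\mathcal Q_{\mathcal X}(\varphi(\Omega))\leq C(n)\Per(\Omega).
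\end{equation}
Let $\Phi:X\to\mathcal B(M;\mathbb Z_2)$ be a $j$-sweepout, and let $U_1,\ldots,U_j$ be disjoint. Writing $\Phi(x)=\partial\Omega_x$, consider the open sets
\[
X_i:=\{x\in X:4d\,\mathcal Q_{U_i}(\varphi(\Omega_x))<\cw(U_i)\}.
\]
They are well defined because $\mathcal Q_{U_i}$ is even. By the claim, no loop in $X_i$ lifts to a path from a set to its complement. Thus $\Phi^*\bar\lambda$ vanishes on each $X_i$. Since $\Phi^*(\bar\lambda^j)\neq0$, some $x$ lies in none of them. At this point
\[
\sum_i\cw(U_i)\leq4d\,\mathcal Q_{\mathcal X}(\varphi(\Omega_x)),
\]
and \eqref{eq:packing} follows from \eqref{eq:poincare}.

\medskip
\noindent\textbf{Step 2: choice of the ordering.}
Let $\tau:=\Lambda_p/p$. For $U\subset\mathcal X$ define
\[
\Psi(U):=\max\sum_i\bigl(\cw(U_i)-\tau\bigr),
\]
where the maximum is over all families of pairwise disjoint subsets of $U$, including the empty family. The function $\Psi$ is nonnegative and superadditive on disjoint sets, and $\cw(U)\leq\Psi(U)+\tau$. Since $\Lambda_j\leq j\tau$ for $j\geq p$, we have $\Psi(\mathcal X)\leq\Lambda_p$.

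Suppose that $\Psi(U)>0$. In an ordering which realizes $\cw(U)$, let $U'$ be the longest initial segment with $\Psi(U')\leq\frac12\Psi(U)$. Let $v$ be the next vertex and $U''$ the rest of $U$. Then $\Psi(U'\cup\{v\})>\frac12\Psi(U)$, so $\Psi(U'')\leq\frac12\Psi(U)$ by superadditivity. At most $2\cw(U)$ edges join different parts of the partition $U=U'\cup\{v\}\cup U''$, and $\Psi(\{v\})=0$.

Start with $\mathcal X$. In each round $j=0,1,\ldots,\lceil\log_2p\rceil-1$, split in this way every piece with $\Psi>0$. Round $j$ splits at most $2^j$ disjoint sets, so it separates at most $2\Lambda_{2^j}$ edges. Every final piece has $\Psi\leq\Lambda_p/p=\tau$, and hence cutwidth at most $2\tau$.

Concatenate optimal orderings of the final pieces. This gives a bijection $\iota:\mathcal X\to\{1,\ldots,\#\mathcal X\}$. Consider a two-coloring of $\mathcal X$ whose color changes at most $p$ times in this order. An edge with ends of different colors either joins two pieces, or lies in one piece and passes over a change of color. So the number of such edges is at most
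\begin{equation}
\label{eq:edges}
2\sum_{2^j<p}\Lambda_{2^j}+2p\tau\leq6\sum_{2^j\leq p}\Lambda_{2^j}\leq C(n)\,\delta^{-n}\sum_{2^j\leq p}\omega_{2^j}(M,g).
\end{equation}

\medskip
\noindent\textbf{Step 3: the linear space.}
Let $r_0$ be half the injectivity radius of $g$. For $v\in\mathcal X$, choose $u_v\in C^\infty(M)$ equal to $d_g(\cdot,v)^2$ on $B_{r_0}(v)$ and at least $r_0^2$ elsewhere. For a polynomial $P$ of degree at most $p$, put
\[
c_v:=P(\iota(v)),\qquad f_P:=\pi_N\Bigl(\sum_{v\in\mathcal X}c_v\,e^{-Ku_v}\Bigr),
\]
where $\pi_N$ is the orthogonal projection onto $E_N(g)$. We will take $K$ large in terms of $\mathcal X$ and $p$, and then $N$ large in terms of $K$. The map $P\mapsto f_P$ is linear.

Normalize $P\neq0$ by $\max_v|c_v|=1$. The normalized polynomials form a compact set, and each has at most $p$ roots. So there is $b>0$, independent of $P$, such that $|c_v|<b$ for at most $p$ vertices. Call these vertices \emph{exceptional}. For fixed $K$, the error made by the projection $\pi_N$ tends to zero in $C^\infty(M)$ as $N\to\infty$, uniformly in the normalized $P$.

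Color each vertex $v$ by the sign of $P$ immediately to the right of $\iota(v)$. The color changes at most $p$ times. Suppose that $v$ is not exceptional and that all its neighbors have its color. On $B_\delta(v)$, the term of $v$ has size at least $be^{-K\delta^2}$. The terms of its neighbors have the same sign or vanish, and every other term has size at most $e^{-4K\delta^2}$. Hence $f_P$ has no zeros in $B_\delta(v)$ when $K$ and $N$ are large.

\medskip
\noindent\textbf{Step 4: the Hausdorff measure estimate.}
Put $R:=0$ if $v$ is not exceptional, and $R:=3p$ if it is. Since the graph is connected, there is a non-exceptional vertex within distance $R\delta$ of $v$. We claim that, for large $K$ and $N$,
\begin{equation}
\label{eq:local}
\cH^n_g\bigl(\{f_P=0\}\cap B_\delta(v)\bigr)\leq C(n,R)\,\delta^n .
\end{equation}

Let $\mathcal Y$ be the set of vertices within distance $(R+5)\delta$ of $v$. Then $\#\mathcal Y\leq C(n,R)$. On $B_{2\delta}(v)$, the terms of the other vertices are exponentially small in $K$, with all their derivatives, relative to
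\[
m(x):=\max_{y\in\mathcal Y}|c_y|e^{-Ku_y(x)}\geq b\,e^{-K(R+2)^2\delta^2}.
\]
Put $r:=1/(K\delta)$. For $x\in B_\delta(v)$, Taylor expansion of the functions $u_y$ gives
\begin{equation}
\label{eq:model}
\frac{f_P(\exp_x(rz))}{m(x)}=\sum_{y\in\mathcal Y}b_y\,e^{\langle\zeta_y,z\rangle}+o(1)\qquad\text{in }C^\infty(\overline{B_2}),
\end{equation}
uniformly in $x$ and $P$, as $N\to\infty$ and then $K\to\infty$. Here $b_y:=c_ye^{-Ku_y(x)}/m(x)$ and $\zeta_y:=2\delta^{-1}\exp_x^{-1}(y)$. They satisfy
\[
\max_y|b_y|=1,\qquad|\zeta_y|\leq2(R+6),\qquad|\zeta_y-\zeta_{y'}|\geq1\quad\text{for }y\neq y' .
\]
The exponential sums with these properties form a compact set of nonzero analytic functions which depends only on $n$ and $R$. In particular $f_P\not\equiv0$. By Lemma \ref{lem:nodal},
\begin{equation}
\label{eq:small-ball}
\cH^n_g\bigl(\{f_P=0\}\cap B_r(x)\bigr)\leq C(n,R)\,r^n\qquad\text{for every }x\in B_\delta(v).
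\end{equation}

If $f_P(x)=0$, then \eqref{eq:model} at $z=0$ shows that two of the $|b_y|$ are at least $1/(2\#\mathcal Y)$. So there are $y\neq y'$ in $\mathcal Y$, with $c_yc_{y'}\neq0$, such that
\[
\Bigl|u_y(x)-u_{y'}(x)-\frac1K\log\Bigl|\frac{c_y}{c_{y'}}\Bigr|\Bigr|\leq\frac{\log(2\#\mathcal Y)}K .
\]
In normal coordinates on $B_{2\delta}(v)$, the function $u_y-u_{y'}$ has gradient at most $C(R)\delta$, and its derivative in one fixed direction is at least $\delta$. Therefore the $r$-neighborhood of $\{f_P=0\}\cap B_\delta(v)$ has volume at most $C(n,R)\delta^nr$. It follows that this set is covered by $C(n,R)(\delta/r)^n$ balls of radius $r$ centered on it. Together with \eqref{eq:small-ball}, this proves \eqref{eq:local}.

The functions $f_P$ thus form a $(p+1)$-dimensional subspace of $E_N(g)$. The balls $B_\delta(v)$ cover $M$. By Step 3, such a ball can contain a zero of $f_P$ only if $v$ is exceptional or lies on an edge with ends of different colors. Combining \eqref{eq:edges} and \eqref{eq:local}, we obtain
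\[
\ell_p(M,g)\leq\ell_p^N(M,g)\leq C(n)\sum_{2^j\leq p}\omega_{2^j}(M,g)+p\,C(n,3p)\,\delta^n .
\]
Letting $\delta\to0$ proves the first inequality of the theorem. The second follows from the monotonicity of the widths.
\end{proof}

\end{document}
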